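\documentclass[11pt, leqno]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=2.80cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Pinching estimates and ancient Ricci flows in dimension five]{Pinching estimates and ancient Ricci flows with nonnegative isotropic curvature in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study complete five-dimensional Ricci flows with nonnegative isotropic curvature. We prove that the ancient ones have nonnegative complex sectional curvature, with no assumption of bounded curvature, noncollapsing or uniform pinching. Cao and Xie recently obtained the four-dimensional counterpart, while in higher dimensions the conclusion was known only under stronger curvature conditions. The main tool is a Hamilton--Ivey estimate with absolute constants. It comes from a family of pinching cones, defined by requiring nonnegative isotropic curvature of an extension of the curvature tensor to two extra dimensions. Unlike the cones of Brendle and Tsiamis, these cones do not force the isotropic curvature to be positive.
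\end{abstract}

\maketitle

\section{Introduction}

A family of Riemannian metrics $g(t)$ on a connected manifold $M^n$ is a Ricci flow if $\partial_tg=-2\Ric$. It is \emph{complete} if every $g(t)$ is complete, and \emph{ancient} if it is defined on an interval $(-\infty,t_*)$. Ancient solutions model singularities, and their curvature tends to be more positive than that of general solutions. In dimension three, singularity models have nonnegative sectional curvature by the estimate of Hamilton and Ivey \cite{Ham95,Ivey}, and B.-L. Chen \cite{Chen} proved the same for all complete ancient solutions.

In higher dimensions some hypothesis is needed, as Ricci-flat metrics show. Extend the metric and the curvature tensor $R$ complex multilinearly. The \emph{complex sectional curvature} of the plane spanned by $x,y\in T_pM\otimes\mathbb C$ is
\[
\sec^{\mathbb C}(x\wedge y)=\frac{R(x,y,\bar x,\bar y)}{|x\wedge y|^2}.
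\]
The plane is \emph{isotropic} if the bilinear metric vanishes on it. A metric has \emph{nonnegative isotropic curvature}, or is \emph{weakly PIC}, if $\sec^{\mathbb C}\geq0$ on isotropic planes \cite{MM}. It is \emph{weakly PIC1} if $\sec^{\mathbb C}\geq0$ on all planes on which the bilinear metric is degenerate, and \emph{weakly PIC2} if $\sec^{\mathbb C}\geq0$ on all planes. The three conditions are preserved on closed manifolds \cite{Ham97,BS,Ngu}. For $n\geq5$, a flow is \emph{uniformly PIC} if its isotropic curvatures are bounded below by a fixed positive multiple of the scalar curvature.

Bamler, Cabezas-Rivas and Wilking \cite[Lemma 4.2]{BCW} showed that weakly PIC1 ancient solutions with bounded curvature are weakly PIC2, and Li and Ni \cite{LN} removed the curvature bound. Brendle \cite{Bre19} proved a Hamilton--Ivey estimate for closed manifolds with positive isotropic curvature in dimensions $n\geq12$. After work of Z. Chen \cite{ZChen} and Cho \cite{Cho}, it was extended to all $n\geq5$ by Brendle and Tsiamis \cite{BT}. Cho and Li \cite{CL} showed that the underlying cones force complete, uniformly PIC ancient solutions to be weakly PIC2.

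Less is known when the solution is only weakly PIC. In dimension four, Cao and Xie asked in \cite[Question 6.1]{CX25} whether such an ancient solution has nonnegative curvature operator, and very recently they proved that it does \cite{CX26}. Their proof uses the decomposition $\Lambda^2=\Lambda^+\oplus\Lambda^-$. For $n\geq5$, Li and Ni \cite{LN} showed that the sum of the two lowest Ricci eigenvalues is nonnegative. For shrinking solitons with strictly positive isotropic curvature, Xu \cite{Xu} recovered uniform PIC from the soliton structure. As far as we know, even nonnegativity of the Ricci curvature was open for general weakly PIC ancient solutions in each dimension $n\geq5$. We settle the problem in dimension five.

\begin{thm}[Ancient solutions]\label{thm:ancient}
Let $(M^5,g(t))$, $t\in(-\infty,t_*)$, be a complete Ricci flow with nonnegative isotropic curvature. Then every $g(t)$ has nonnegative complex sectional curvature. In particular, its sectional and Ricci curvatures are nonnegative.
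\end{thm}

Throughout, $\sigma$ denotes the scalar curvature.

\begin{cor}\label{cor:ancient}
Let $(M^5,g(t))$ be as in Theorem \ref{thm:ancient}.
\begin{enumerate}[label=(\alph*)]
\item The universal cover of each time slice is the Riemannian product of a closed manifold and a manifold diffeomorphic to a Euclidean space. Either factor may be a point.
\item If the curvature is bounded on compact time intervals, then $\partial_t\sigma+2\langle\nabla\sigma,X\rangle+2\Ric(X,X)\geq0$ for every vector $X$.
\end{enumerate}
Moreover, every complete, weakly PIC steady gradient Ricci soliton of dimension five is weakly PIC2.
\end{cor}

\begin{rem}[Models]
The ancient flows on $S^2\times\mathbb R^3$, $S^2\times S^3$, $S^2\times S^2\times\mathbb R$ and $\mathbb{CP}^2\times\mathbb R$, and the product of the cigar with $\mathbb R^3$, are weakly but not uniformly PIC. The product $S^3\times\mathbb H^2$ of space forms of curvature $1$ and $-1$ is also weakly PIC, so the conclusion of Theorem \ref{thm:ancient} does not follow from the curvature condition alone.
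\end{rem}

\begin{rem}[Dimensions]
We do not settle the case $n\geq6$. Remark \ref{rem:dimension} identifies the step that is specific to dimension five.
\end{rem}

\subsection{A Hamilton--Ivey estimate with absolute constants}

The estimates of \cite{Bre19,BT} depend on a positive lower bound for the ratio of isotropic to scalar curvature. The next one depends on no data at all.

\begin{thm}[Pinching estimate]\label{thm:HI}
There is an absolute constant $C_0$ such that every complete, weakly PIC Ricci flow $(M^5,g(t))$, $t\in(0,t_*)$, satisfies
\[
\sec^{\mathbb C}\geq-C_0\,\frac{\sigma+t^{-1}}{\bigl(\log(2+t\sigma)\bigr)^{1/4}}\quad\text{on }M\times(0,t_*).
\]
\end{thm}

In particular, the estimate holds along the flow of any closed, weakly PIC five-manifold. We make no claim that the exponent $\frac14$ is optimal.

\subsection{Proofs of the main results}

\subsubsection*{The cones}
Brendle and Schoen \cite{BS} described weak PIC2 as weak PIC of $M\times\mathbb R^2$. We give the two extra directions a small curvature. Their mixed curvatures with $TM$ are prescribed by
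\[
T=\eps\Ric+\frac{\eps^2}{2(1-4\eps)}\,\sigma g,\qquad 0<\eps<\tfrac14 .
\]
Asking the extended tensor to be weakly PIC defines a convex cone $\mathcal C_\eps$. It is the whole weakly PIC cone for $\eps$ close to $\frac14$, and it approaches the weakly PIC2 cone as $\eps\to0$. Because $\Ric$ solves the Lichnerowicz heat equation, the reaction terms of first order in $\eps$ are nonnegative. The difficulty is the sign of those of order $\eps^2$.

\subsubsection*{The reaction terms}
At an isotropic plane of zero curvature, the proofs that PIC is preserved \cite{BS,Ngu,Wil} use that the Hermitian part of the second variation is nonnegative. We use that it also dominates the complex bilinear part, an idea that goes back to Mok \cite{Mok} in the K\"ahler setting. For the extended tensor, the bilinear part is largely determined by $T$, and this yields a gain of the right order. In dimension five the Bianchi identity controls the resulting cross terms.

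\subsubsection*{Localization}
The cones $\mathcal C_\eps$ are not transversally invariant, since their boundaries contain product metrics. However, the reaction terms are positive at every plane that can detect a failure of $R\in\mathcal C_\eps$. If $R$ is within $O(1/t)$ of one cone, its distance $\nu$ to a nearby cone therefore satisfies $(\partial_t-\Delta)\nu\leq-\nu^2$ wherever $t\nu$ is large. Chen's localization \cite{Chen} gives $\nu=O(1/t)$, and we iterate.

\subsection{Paper structure}
Section \ref{sec:notation} sets up notation and the variation formulas, and Section \ref{sec:loc} contains the localization lemma. In Section \ref{sec:cones} we define the cones and estimate the reaction terms. Theorem \ref{thm:HI} is proved in Section \ref{sec:HI}, and the results on ancient solutions in Section \ref{sec:ancient}.

\section{Notation and known results}\label{sec:notation}

We write $x\cdot y$ for the complex bilinear inner product and $|x|^2=x\cdot\bar x$. A vector $z$ is \emph{null} if $z\cdot z=0$. Orthogonality always refers to the bilinear product. For a curvature tensor $R$ and a symmetric two-tensor $T$ we set
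\[
R[x\wedge y]=R(x,y,\bar x,\bar y),\qquad T[x]=T(x,\bar x),\qquad (R*T)_{ik}=\sum_{p,q}R_{ipkq}T_{pq}.
\]
Sectional curvatures are $R_{ijij}$, and $I$ is the tensor of constant curvature one. The letters $c$ and $C$, without indices, denote positive absolute constants.

In an evolving orthonormal frame, $(\partial_t-\Delta)R=2Q(R)$ by \cite{Ham86}, where
\[
Q(R)_{ijkl}=\frac12\sum_{p,q}R_{ijpq}R_{klpq}+\sum_{p,q}\bigl(R_{ipkq}R_{jplq}-R_{iplq}R_{jpkq}\bigr).
\]
The Ricci tensor of $Q(R)$ is $R*\Ric$, and its scalar curvature is $|\Ric|^2$. A weakly PIC algebraic curvature tensor on $\mathbb R^5$ satisfies
\begin{equation}\label{eq:PIC}
|R|\leq C\sigma,\qquad \Ric\leq\tfrac12\sigma g.
\end{equation}
For the first inequality see \cite[Remark 2.2]{BN}. The second says that the restriction of $R$ to a hyperplane, which is weakly PIC, has nonnegative scalar curvature.

Let $S$ be a weakly PIC algebraic curvature tensor in any dimension, and let $x,y$ span an isotropic plane with $S[x\wedge y]=0$. Choose $x^*,y^*$ spanning an isotropic plane, with $x\cdot x^*=y\cdot y^*=1$ and $x\cdot y^*=y\cdot x^*=0$. Let $U$ be the orthogonal complement of these four vectors, with a basis $f_i$ such that $f_i\cdot f_j=\delta_{ij}$. Define the two-form $\Phi=S(\cdot,\cdot,\bar x,\bar y)$, with $|\Phi|^2=\sum_{p<q}|\Phi_{pq}|^2$, and
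\begin{gather*}
A_{ij}=S(x,f_i,\bar x,\bar f_j),\qquad C_{ij}=S(x,f_i,\bar y,\bar f_j),\qquad Y_{ij}=S(y,f_i,\bar y,\bar f_j),\\
D=D(A,C,Y)=\sum_{i,j}\bigl(A_{ij}Y_{ij}-C_{ij}\overline{C_{ji}}\bigr).
\end{gather*}
For $X=(\xi,\eta)$ and $X'=(\xi',\eta')$ in $U\oplus U$, put
\begin{align*}
\mathcal L(X)&=\sum_{i,j}\bigl(A_{ij}\eta_i\bar\eta_j-2\re(C_{ij}\eta_i\bar\xi_j)+Y_{ij}\xi_i\bar\xi_j\bigr),\\
\mathcal S(X,X')&=\Phi(\xi,\eta')+\Phi(\xi',\eta)-(\xi\cdot\xi')\Phi(x^*,y)-(\eta\cdot\eta')\Phi(x,y^*)-(\xi\cdot\eta'+\xi'\cdot\eta)\Phi(x,x^*).
\end{align*}
The next lemma is the computation of \cite{BS,Ngu,Wil}, with the bilinear part $\mathcal S$ retained.

\begin{lem}\label{lem:variation}
In this setting the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\Phi(x,\cdot)$ and $\Phi(y,\cdot)$ vanish on $U$, and $\Phi(x,x^*)+\Phi(y,y^*)=0$.
\item $\mathcal L(X)+\mathcal L(X')+2\re\mathcal S(X,X')\geq0$ for all $X,X'$.
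\item $Q(S)[x\wedge y]=|\Phi|^2+D$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda\in\mathbb C$ and $\xi,\eta\in U$, the planes $(x+\lambda y^*)\wedge(y-\lambda x^*)$ and
\[
\bigl(x+\xi-\tfrac12(\xi\cdot\xi)x^*\bigr)\wedge\bigl(y+\eta-\tfrac12(\eta\cdot\eta)y^*-(\xi\cdot\eta)x^*\bigr)
\]
are isotropic. The first variation of $S[\,\cdot\,]$ along these families gives (i). The second order term along the second family is $\mathcal L(X)+\re\mathcal S(X,X)$, which is therefore nonnegative. Evaluating it on $e^{i\phi}X+e^{-i\phi}X'$ and averaging in $\phi$ gives (ii).

The first sum in the definition of $Q$ contributes $|\Phi|^2$. The Hermitian form $S(\omega,\bar\omega')$ on $\Lambda^2$ induces one on $\Lambda^2(\Lambda^2)$, and the second sum is its value on
\[
\sum_p(x\wedge e_p)\wedge(y\wedge e_p)=(x\wedge y)\wedge(x\wedge x^*+y\wedge y^*)+\sum_i(x\wedge f_i)\wedge(y\wedge f_i).
\]
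By (i), $x\wedge y$ is $S$-orthogonal to every bivector on the right, itself included. Only the last sum contributes, and it gives $D$.
\end{proof}

If a form such as $\mathcal L$ is nonnegative, its blocks are the Gram matrices of vectors $a_i,b_i$ in a Hermitian space. Hence
\begin{equation}\label{eq:Dpositive}
\mathcal L\geq0\quad\Longrightarrow\quad D(A,C,Y)=\Bigl|\sum_ia_i\wedge b_i\Bigr|^2\geq0.
\end{equation}

\section{Localization lemma}\label{sec:loc}

We say that $(\partial_t-\Delta)u\leq-u^2$ holds at a point \emph{in the barrier sense} if it holds there for a smooth function touching $u$ from below. The following is a version of Chen's argument \cite{Chen}.

\begin{lem}\label{lem:loc}
Let $(M^5,g(t))$, $t\in(0,t_*)$, be a complete Ricci flow, and let $\Lambda\geq1$. Let $u$ be a continuous function such that $(\partial_t-\Delta)u\leq-u^2$ in the barrier sense wherever $u>\Lambda/t$. Then $u\leq\Lambda/t$ everywhere.
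\end{lem}

\begin{proof}
Fix $x_0\in M$ and $0<t_0<t_1<t_*$. Choose $r_0>0$ such that $\Ric\leq4r_0^{-2}$ on $B_t(x_0,r_0)$ for all $t\in[t_0,t_1]$. By \cite[Lemma 8.3]{Per}, the distance $d_t$ from $x_0$ satisfies $(\partial_t-\Delta)d_t\geq-7/r_0$ outside this ball, in the sense of upper barriers. Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\varphi''|\leq C$ and $\varphi'^2\leq C\varphi$. For large $r$, the function
\[
\phi=\varphi\Bigl(\frac{d_t+7(t-t_0)/r_0}{r}\Bigr)
\]
equals $1$ near $\{d_t\leq r_0\}$. So $(\partial_t-\Delta)\phi\leq Cr^{-2}$ and $|\nabla\phi|^2\leq Cr^{-2}\phi$ in the barrier sense.

The function $G=(t-t_0)\phi u$ attains its maximum on $M\times[t_0,t_1]$. If this maximum exceeds $\Lambda$, then $u>\Lambda/t$ at the maximum point. Working with the barriers, there we have $\phi\nabla u=-u\nabla\phi$ and
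\[
0\leq(\partial_t-\Delta)G\leq u\,\bigl(1-G+Ct_1r^{-2}\bigr).
\]
Thus $G\leq\max\{\Lambda,1+Ct_1r^{-2}\}$. Let $r\to\infty$, and then $t_0\to0$.
\end{proof}

As a first application, we record a finite time version of \cite[Proposition 5.2]{LN}.

\begin{lem}\label{lem:ric}
On a complete, weakly PIC Ricci flow $(M^5,g(t))$, $t\in(0,t_*)$, every unit null vector $z$ satisfies $\Ric[z]\geq-1/t$.
\end{lem}

\begin{proof}
Let $\lambda_1\leq\dots\leq\lambda_5$ be the Ricci eigenvalues. The minimum of $\Ric[z]$ is $\rho=\frac12(\lambda_1+\lambda_2)$. In an eigenframe put $\mu_a=R_{1a1a}+R_{2a2a}$ and $x_a=\lambda_a-\rho$ for $a=3,4,5$. The upper barrier $\frac12(\Ric_{11}+\Ric_{22})$ of $\rho$ has heat operator
\[
2\rho^2+\sum_a\mu_ax_a=2\rho^2+\frac12\sum_{\text{cyclic}}(\mu_a+\mu_b)(x_a+x_b-x_c).
\]
Weak PIC gives $\mu_a+\mu_b\geq0$. Where $\rho<0$, \eqref{eq:PIC} gives $x_a+x_b-x_c=\sigma-2\lambda_c-3\rho\geq0$. So Lemma \ref{lem:loc} applies to $-\rho$ with $\Lambda=1$.
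\end{proof}

\section{A family of pinching cones}\label{sec:cones}

\subsection{Definition and first properties}

Fix $\eps\in(0,\frac14)$. For an algebraic curvature tensor $R$ on $\mathbb R^5$, set
\[
\delta=\frac{\eps^2}{2(1-4\eps)},\qquad\kappa=\delta\sigma,\qquad k=\frac\kappa\eps,\qquad T=\eps\Ric+\kappa g.
\]
Then
\begin{equation}\label{eq:parameters}
\delta=\tfrac12\eps^2+4\eps\delta,\qquad k=\tfrac12\eps\sigma+4\kappa.
\end{equation}
Let $\hat R$ be the algebraic curvature tensor on $\mathbb R^5\oplus\mathbb R^2$ that is block diagonal with respect to
\[
\Lambda^2\mathbb R^7=\Lambda^2\mathbb R^5\oplus(\mathbb R^5\wedge e_6)\oplus(\mathbb R^5\wedge e_7)\oplus\mathbb R\,e_6\wedge e_7,
\]
with blocks $R$, $T$, $T$ and $k/4$. It depends linearly on $R$, so
\[
\mathcal C_\eps=\{R:\hat R\text{ is weakly PIC}\}
\]
is a closed, convex, $O(5)$-invariant cone of weakly PIC tensors. It contains $I$ in its interior.

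We use two kinds of linear functionals $Z$, each with a weight $\mathsf n$. All vectors below lie in $\mathbb C^5$.
\begin{itemize}
\item \emph{Type I.} Here $z$ is a unit null vector, $w\cdot z=w\cdot\bar z=0$, $w\cdot w=1$, and
\[
Z(R)=R[z\wedge w]+T[z],\qquad\mathsf n=1.
\]
\item \emph{Type II.} Here $z_1,z_2$ are null, $z_1\cdot z_2=1$, and
\[
Z(R)=R[z_1\wedge z_2]+T[z_1]+T[z_2]+\tfrac k4,\qquad\mathsf n=|z_1|^2+|z_2|^2\geq2.
\]
\end{itemize}
With $p=(e_6+ie_7)/\sqrt2$, these are the values of $\hat R$ on the isotropic planes $z\wedge(w+ie_6)$ and $(z_1+p)\wedge(z_2-\bar p)$. Hence they are nonnegative on $\mathcal C_\eps$.

\begin{lem}\label{lem:cones}
There is an absolute $\eps_0\in(0,\frac14)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\mathcal C_{\eps_0}$ contains every weakly PIC tensor.
\item If $\eps\leq\eps_0$ and $R\in\mathcal C_\eps$, then $\sec^{\mathbb C}\geq-C\eps\sigma$.
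\item Let $R\in\partial\mathcal C_\eps$ have strictly positive isotropic curvature, and let $\Ric[z]\geq0$ for all null $z$. Then $Z(R)=0$ for some $Z$ of type I or II.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $x+x'$, $y+y'$ be a unitary basis of an isotropic plane, with $x,y\in\mathbb C^5$ and $x',y'\in\mathbb C^2$. Put $d=|x'|^2+|y'|^2$. The bilinear Gram matrix of $x,y$ has size $O(d)$, and the Gram map is a submersion on linearly independent pairs. So, for small $d$, the pair $(x,y)$ is within $Cd$ of an isotropic pair. By \eqref{eq:PIC} we get $R[x\wedge y]\geq-Cd\sigma$, a bound that is trivial when $d$ is not small. The component of $(x+x')\wedge(y+y')$ outside $\Lambda^2\mathbb C^5$ has squared norm at least $d/2$, and the last three blocks of $\hat R$ are at least $(\delta-C)\sigma$. Since $\delta\to\infty$ as $\eps\to\frac14$, the claim follows.

(ii) By Takagi's factorization, every complex plane has a unitary basis $x,y$ with $x\cdot y=0$ and $x\cdot x,\,y\cdot y\in[0,1]$. The vectors $x+i\sqrt{x\cdot x}\,e_6$ and $y+i\sqrt{y\cdot y}\,e_7$ span an isotropic plane. Hence $R[x\wedge y]\geq-2|T|-k/4\geq-C\eps\sigma$.

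(iii) By compactness, $\hat R$ vanishes on some isotropic plane, and its projection to $\mathbb C^2$ is nonzero. If the projection is onto, the plane has a basis $z_1+p$, $z_2-\bar p$ as in type II. Otherwise it has a basis $z$, $w+w'$, where $z\in\mathbb C^5$ is unit and null, $w\in\mathbb C^5$ is orthogonal to $z$ and $\bar z$, and $0\neq w'\in\mathbb C^2$ satisfies $w'\cdot w'=-w\cdot w$. Then $R[z\wedge w]=-|w'|^2T[z]<0$, so $w\cdot w\neq0$, and we rescale to get $w\cdot w=1$. Now $|w'|\geq1$, so $R[z\wedge w]+T[z]\leq0$, and equality must hold.
\end{proof}

The rest of this section proves the following inequality.

\begin{prop}\label{prop:reaction}
Let $R\in\mathcal C_\eps$ satisfy $\sigma>0$ and $\Ric[z]\geq0$ for all null $z$. If $Z$ is of type I or II and $Z(R)=0$, then
\[
Z(Q(R))\geq\tfrac1{160}\,\eps^5\,\mathsf n\,\sigma^2.
\]
\end{prop}

Fix such an $R$. By \eqref{eq:PIC} and \eqref{eq:parameters}, every unit null vector $z$ satisfies
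\begin{equation}\label{eq:Tbounds}
\kappa\leq T[z]\leq h_+,\qquad\text{where }h_+=\tfrac12\eps\sigma+\kappa=(1-3\eps)k.
\end{equation}
Rescaling the two vectors in the type II inequality gives, for all null $z_1,z_2$,
\begin{equation}\label{eq:global}
R[z_1\wedge z_2]+2|z_1\cdot z_2|\sqrt{T[z_1]T[z_2]}+\tfrac k4|z_1\cdot z_2|^2\geq0.
\end{equation}

For $j=1,2$, let $\hat R_j$ be the restriction of $\hat R$ to $\mathbb R^{5+j}$. By the definition of $Q$, the tensor $Q(\hat R_j)$ is again block diagonal, with blocks
\begin{equation}\label{eq:Qhat}
Q(R)+j\,T\wedge T,\qquad R*T+T^2+(j-1)\tfrac k4T,\qquad\bigl(\tfrac k4\bigr)^2+|T|^2.
\end{equation}
Here $(T\wedge T)[x\wedge y]=T[x]T[y]-|T(x,\bar y)|^2$, and the last block is absent for $j=1$. On the other hand, the two-tensor $T$ associated with $Q(R)$ is
\begin{equation}\label{eq:TQ}
\eps R*\Ric+\delta|\Ric|^2g=R*T+\delta\bigl(|\Ric|^2g-\sigma\Ric\bigr).
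\end{equation}

\subsection{Zeros of type II}

Apply Lemma \ref{lem:variation} to $\hat R$ with
\[
x=z_1+p,\qquad y=z_2-\bar p,\qquad x^*=\tfrac12(z_2+\bar p),\qquad y^*=\tfrac12(z_1-p).
\]
Then $\dim U=3$. Write $T_i=T[z_i]$ and $T_{12}=T(z_1,\bar z_2)$. Using $Z(R)=0$, we find
\[
\Phi(x,x^*)=-T_1-\tfrac k4,\qquad\Phi(y,y^*)=T_2+\tfrac k4,\qquad\Phi(x,y^*)=T_{12},\qquad\Phi(x^*,y)=\overline{T_{12}}.
\]
In particular $T_1=T_2$. We claim that
\begin{equation}\label{eq:DII}
D\geq3|\beta|,\qquad\text{where }\beta=\bigl(T_1+\tfrac k4\bigr)^2-|T_{12}|^2.
\end{equation}
By approximation we may assume $\mathcal L>0$. Let $\Omega$ be the bivector $\sum_i(f_i,0)\wedge(0,f_i)$. In an $\mathcal L$-unitary basis, the matrix of $\Omega$ has squared Hilbert--Schmidt norm $2D$, and the matrix of $\mathcal S$ has operator norm at most one by Lemma \ref{lem:variation}(ii). By Schur's inequality, the squared moduli of the eigenvalues of the endomorphism $\Omega\mathcal S$ sum to at most $2D$. On $U\oplus U=U\otimes\mathbb C^2$ this endomorphism has the form $\pm\Phi|_U\otimes1+1\otimes J$, where $J$ is traceless with determinant $-\beta$. Its eigenvalues thus come in three pairs $\mu_i\pm\sqrt\beta$, and \eqref{eq:DII} follows.

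Let $\Phi_0=R(\cdot,\cdot,\bar z_1,\bar z_2)$, so that $|\Phi|^2=|\Phi_0|^2+|Tz_1|^2+|Tz_2|^2+(k/4)^2$. Put $\rho_i=\Ric[z_i]/|z_i|^2$. Lemma \ref{lem:variation}(iii), \eqref{eq:Qhat} and \eqref{eq:TQ} give
\begin{align*}
Z(Q(R))&=|\Phi_0|^2+D-2\bigl(T_1^2-|T_{12}|^2\bigr)-\tfrac k4(T_1+T_2)-|T|^2\\
&\qquad+\tfrac{\delta}{4\eps}|\Ric|^2+\delta\sum_i|z_i|^2\bigl(|\Ric|^2-\sigma\rho_i\bigr).
\end{align*}
Since $Z(R)=0$, we have $|\Phi_0|\geq(T_1+T_2)/(|z_1||z_2|)\geq2\kappa$. We also use $D\geq2\beta$, the identity $\frac k4T_i=\frac\kappa4(k+\rho_i)|z_i|^2$, and $|T|^2=\eps^2|\Ric|^2+2\kappa\eps\sigma+5\kappa^2$. This yields
\[
Z(Q(R))\geq\tfrac14\kappa k\,\mathsf n+\tfrac18k^2-\kappa^2-2\kappa\eps\sigma+\bigl(\tfrac\delta{4\eps}-\eps^2\bigr)|\Ric|^2+\delta\sum_i|z_i|^2\bigl(|\Ric|^2-\tfrac34\sigma\rho_i\bigr).
\]
The last sum is nonnegative, because $|\Ric|^2\geq2\rho_i^2+\frac13(\sigma-2\rho_i)^2\geq\frac34\sigma\rho_i$. Moreover $\frac\delta{4\eps}\geq2\eps^2$, $|\Ric|^2\geq\frac15\sigma^2$ and $\frac14\mathsf n\geq\frac1{16}\mathsf n+\frac38$. With \eqref{eq:parameters} we conclude that
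\[
Z(Q(R))\geq\tfrac1{16}\kappa k\,\mathsf n+\Bigl(\tfrac52\kappa^2-\tfrac{21}{16}\kappa\eps\sigma+\tfrac15\eps^2\sigma^2\Bigr)\geq\tfrac1{16}\kappa k\,\mathsf n\geq\tfrac1{64}\eps^3\mathsf n\,\sigma^2.
\]
This proves Proposition \ref{prop:reaction} for type II.

\subsection{Zeros of type I: the second variation}

Choose an orthonormal basis of $\mathbb R^5$ and $\vartheta\geq0$ such that
\[
z=\tfrac1{\sqrt2}(e_1+ie_2),\qquad w=\cosh\vartheta\,e_3+i\sinh\vartheta\,e_4.
\]
Put $f=\cosh\vartheta\,e_4-i\sinh\vartheta\,e_3$, $m=\cosh2\vartheta$ and $s=\sinh2\vartheta$. Then $|w|^2=|f|^2=m$, $\bar w\cdot f=-is$, and
\begin{equation}\label{eq:frame}
\begin{gathered}
w=m\bar w+is\bar f,\qquad f=m\bar f-is\bar w,\qquad w\wedge f=\bar w\wedge\bar f=e_3\wedge e_4,\\
e_3\otimes e_3+e_4\otimes e_4=m(w\otimes\bar w+f\otimes\bar f)+is(w\otimes\bar f-f\otimes\bar w).
\end{gathered}
\end{equation}
There is no upper bound for $m$, so we keep track of the dependence on it.

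Apply Lemma \ref{lem:variation} to $\hat R_1$ with $x=z$, $y=w+ie_6$, $x^*=\bar z$, $y^*=\frac12(w-ie_6)$, and with the basis $f_4=f$, $f_5=e_5$ of $U$. Thus
\[
A_{ij}=R(z,f_i,\bar z,\bar f_j),\qquad C_{ij}=R(z,f_i,\bar w,\bar f_j),\qquad Y_{ij}=R(w,f_i,\bar w,\bar f_j)+T(f_i,\bar f_j).
\]
We use the abbreviations
\begin{gather*}
\ell=1/\eps>4,\qquad\rho=\Ric[z],\qquad h=T[z]=\eps(\rho+k),\qquad K=R_{1212},\qquad P(v)=R(z,v,\bar z,z),\\
\gamma=T(z,\bar w),\qquad\gamma'=iT(z,\bar f),\qquad q=T(z,e_5),\qquad N=R(z,w,\bar f,e_5).
\end{gather*}
The equation $Z(R)=0$ and Lemma \ref{lem:variation}(i) say that
\begin{equation}\label{eq:first}
R[z\wedge w]=-h,\qquad R(z,w,\bar z,\bar f_i)=0,\qquad R(z,w,\bar w,\bar f_i)=T(z,\bar f_i),\qquad P(w)=\gamma.
\end{equation}
In particular $\Phi(x,y^*)=-h$, $\Phi(x,x^*)=\bar\gamma$ and $\Phi(f,e_5)=\bar N$. The planes $z\wedge(w+if_j)$ are isotropic, so
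\[
\tau=m(A_{44}-h)\qquad\text{and}\qquad\alpha=A_{55}-h
\]
are nonnegative. From \eqref{eq:frame} and \eqref{eq:first} we get
\begin{equation}\label{eq:rho}
\rho=K+\tau+A_{55},\qquad R[z\wedge\bar w]=s^2A_{44}-m^2h=\frac{s^2}m\tau-h.
\end{equation}

\begin{lem}\label{lem:traces}
The matrix $C$ satisfies
\begin{align}
mC_{44}+C_{55}&=\ell\gamma-s\gamma'-P(\bar w),\label{eq:trace1}\\
C_{45}-mC_{54}&=N+is\bigl(\ell q-P(e_5)\bigr).\label{eq:trace2}
\end{align}
\end{lem}

\begin{proof}
Computing $\ell\gamma=\Ric(z,\bar w)$ with \eqref{eq:frame} and \eqref{eq:first} gives \eqref{eq:trace1}. With $B=R(z,f,e_5,\bar f)$, the same computation for $\ell q=\Ric(z,e_5)$ gives
\[
\ell q-P(e_5)=-mq-isN+isC_{45}+mB.
\]
The Bianchi identity $R(z,w,f,e_5)+R(z,f,e_5,w)+R(z,e_5,w,f)=0$ reads
\[
(mN-isq)+(isB-mC_{45})+C_{54}=0.
\]
Eliminating $B$ and using $m^2-s^2=1$, we obtain \eqref{eq:trace2}.
\end{proof}

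Now define
\[
\theta=\frac1{\ell+m+\frac54},\qquad\mathsf Y=mY_{44}+Y_{55},\qquad\mathcal P=\frac m{m+1}|P(\bar w)|^2+\frac{s^2}m|P(e_5)|^2.
\]

\begin{lem}\label{lem:main}
We have
\[
Z(Q(R))\geq mh^2-hT[w]+\theta h\mathsf Y-\frac\theta{\ell+1}\mathcal P+\delta\sum_{j=3}^5\Ric_{jj}(\Ric_{jj}-\rho).
\]
\end{lem}

\begin{proof}
Let $\Phi_0=R(\cdot,\cdot,\bar z,\bar w)$, so that $|\Phi|^2=|\Phi_0|^2+|Tz|^2$. By Lemma \ref{lem:variation}(iii), \eqref{eq:Qhat} and \eqref{eq:TQ},
\begin{equation}\label{eq:ZQ}
Z(Q(R))=|\Phi_0|^2+D-hT[w]+|\gamma|^2+\delta\bigl(|\Ric|^2-\sigma\rho\bigr).
\end{equation}
Evaluate $R(z,w,\cdot,\cdot)$ on the unitary basis $z,\bar z,e_3,e_4,e_5$. By \eqref{eq:first}, the pair $(\bar z,z)$ contributes $|\gamma|^2$, the pairs $(\bar z,e_j)$ contribute $mh^2$, and the pair $(e_3,e_4)$ contributes $|\gamma'|^2$. The pairs $(e_3,e_5)$ and $(e_4,e_5)$ contribute $|q\bar w+N\bar f|^2$. Hence
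\begin{equation}\label{eq:Phi}
|\Phi_0|^2\geq mh^2+|\gamma|^2+|\gamma'|^2+m\bigl(|q|^2+|N|^2\bigr)-2s\re(iq\bar N).
\end{equation}
Next, $|\Ric|^2\geq2\rho^2+4\sum_{j=3}^4|\Ric(z,e_j)|^2+\sum_{j=3}^5\Ric_{jj}^2$ and $4\delta\geq2\eps^2$. Since $\sum_{j=3}^4|T(z,e_j)|^2=|\gamma\bar w-i\gamma'\bar f|^2$, we get
\begin{equation}\label{eq:Ricsq}
\delta\bigl(|\Ric|^2-\sigma\rho\bigr)\geq2m\bigl(|\gamma|^2+|\gamma'|^2\bigr)+4s\re(\bar\gamma\gamma')+\delta\sum_{j=3}^5\Ric_{jj}(\Ric_{jj}-\rho).
\end{equation}

To estimate $D$, set $p_4=m\theta$ and $p_5=\theta$. In Lemma \ref{lem:variation}(ii) take $X'=(0,\eta')$ with $\eta'_i=-p_i\bar\eta_i$. Then $\mathcal S(X,X')=\Phi(\xi,\eta')+h\,\eta\cdot\eta'-\bar\gamma\,\xi\cdot\eta'$. The left-hand side of (ii) becomes a nonnegative Hermitian form in $(\xi,\eta)$ with blocks $A^\sharp$, $C^\sharp$, $Y$, where
\[
A^\sharp_{ij}=A_{ij}-2hp_i\delta_{ij}+p_ip_j\overline{A_{ij}},\qquad C^\sharp=C+\begin{pmatrix}-p_4\gamma&-p_4N\\p_5N&-p_5\gamma\end{pmatrix}.
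\]
By \eqref{eq:Dpositive}, $D(A^\sharp,C^\sharp,Y)\geq0$. Expanding,
\begin{equation}\label{eq:D}
\begin{aligned}
D&\geq2\theta h\mathsf Y-\sum_{i,j}p_ip_j\overline{A_{ij}}Y_{ij}-2\theta\re\bigl(\bar\gamma(mC_{44}+C_{55})\bigr)+\theta^2(m^2+1)|\gamma|^2\\
&\qquad+2\theta\re\bigl(\bar N(C_{45}-mC_{54})\bigr)-2m\theta^2|N|^2.
\end{aligned}
\end{equation}
Inequality \eqref{eq:global} for the pair $z,\bar z$ gives $K\geq-2h-k/4$. Since $h\leq k$ by \eqref{eq:Tbounds},
\[
mA_{44}+A_{55}=\rho-K+mh\leq\rho+k+\tfrac54h+mh=h/\theta.
\]
As $A$ and $Y$ are nonnegative, the sum in \eqref{eq:D} is at most $\theta^2(mA_{44}+A_{55})\mathsf Y\leq\theta h\mathsf Y$.

Insert \eqref{eq:Phi}--\eqref{eq:D} and Lemma \ref{lem:traces} into \eqref{eq:ZQ}. The terms containing $\gamma$ or $\gamma'$ add up to
\[
\bigl(2m+2(1-\theta\ell)+\theta^2(m^2+1)\bigr)|\gamma|^2+(2m+1)|\gamma'|^2+2s(2+\theta)\re(\bar\gamma\gamma')+2\theta\re\bigl(\bar\gamma P(\bar w)\bigr).
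\]
Minimizing in $\gamma'$ subtracts $s^2(2+\theta)^2/(2m+1)$ from the coefficient of $|\gamma|^2$. Since $1-\theta\ell\geq m\theta$, what remains of this coefficient is at least
\[
2m-\frac{4s^2}{2m+1}=\frac{2m+4}{2m+1}\geq\frac{m+1}m.
\]
These terms are therefore at least $-\theta^2\frac m{m+1}|P(\bar w)|^2$, and $\theta\leq1/(\ell+1)$.

The terms containing $q$ or $N$ add up to
\[
m\bigl(|q|^2+|N|^2\bigr)-2s(1-\theta\ell)\re(iq\bar N)+2\theta(1-m\theta)|N|^2-2\theta s\re\bigl(iP(e_5)\bar N\bigr).
\]
After minimizing in $q$, the coefficient of $|N|^2$ is at least $m\theta\ell(2-\theta\ell)$. This is at least $m\theta(\ell+1)$, because $\ell(1-\theta\ell)=\bigl(\ell^{-1}+(m+\frac54)^{-1}\bigr)^{-1}\geq1$. These terms are therefore at least $-\frac\theta{\ell+1}\frac{s^2}m|P(e_5)|^2$.
\end{proof}

\begin{rem}\label{rem:dimension}
For $n\geq6$, the component $\Ric(z,e_5)$ also contains $\sum_{j\geq6}R(z,e_j,e_5,e_j)$. This sum enters \eqref{eq:trace2}, and we do not know how to absorb it uniformly in $m$.
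\end{rem}

\subsection{Zeros of type I: the remaining terms}

We now use \eqref{eq:global} on planes away from $z\wedge w$. Put
\[
H=\sqrt{hh_+}\geq h,\qquad E=2H-h+\tfrac k4,\qquad\tilde K=K+2H+\tfrac k4.
\]
Then $\tilde K\geq0$, and $\tilde K+\alpha+\tau=\rho+E$ by \eqref{eq:rho}.

\begin{lem}\label{lem:P}
We have $\displaystyle\frac{\mathcal P}{(\ell+1)h}\leq\bigl(m-\tfrac34\bigr)(\rho+E-\tau)+\tfrac15(m-1)h$.
\end{lem}

\begin{proof}
Let $v\in\{\bar w,e_5\}$ and $\lambda\in\mathbb C\setminus\{0\}$. The vector $z_2=v+\lambda\bar z-\frac1{2\lambda}z$ is null, $z\cdot z_2=\lambda$, and $2|\lambda||z_2|\leq2|\lambda|^2+|v|^2$. By \eqref{eq:global} and \eqref{eq:Tbounds},
\[
R[z\wedge v]+H|v|^2+2\re\bigl(\bar\lambda P(v)\bigr)+\tilde K|\lambda|^2\geq0.
\]
Thus $|P(v)|^2\leq\tilde K\bigl(R[z\wedge v]+H|v|^2\bigr)$. Using \eqref{eq:rho},
\begin{align*}
\mathcal P&\leq\tilde K\Bigl[(m-1)\tau+\frac m{m+1}(mH-h)+\frac{m^2-1}m(\alpha+h+H)\Bigr]\\
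&\leq\tilde K\bigl[(m-1)(\tau+2\alpha+h+2H)+H\bigr].
\end{align*}
Let $L=(\ell+1)h=\rho+k+h$ and $F=4H-h-\frac34k$. Then $\tau+\alpha+h+2H=L+F-\tilde K$, so
\[
\frac{\mathcal P}L\leq(m-1)\Bigl(\frac{\tilde K}L\alpha+\tilde K+\frac{\max\{F,0\}^2}{4L}\Bigr)+\frac HL\tilde K.
\]
Recall that $H^2=(1-3\eps)hk$. This has three consequences.
\begin{itemize}
\item $2H\leq2h+k/2$, so $\tilde K\leq\rho+E\leq L$.
\item $k\leq\ell h$ gives $H^2\leq(\ell-3)h^2\leq L^2/16$.
\item $4H\leq\frac34k+\frac{16}3(1-3\eps)h$, so $F\leq(\frac{13}3-16\eps)h$. The maximum of $\eps(\frac{13}3-16\eps)^2$ on $[0,\frac14]$ is $\frac{2197}{2916}<\frac45$. Hence $\max\{F,0\}^2/(4L)\leq h/5$.
\end{itemize}
It follows that $\mathcal P/L\leq(m-1)(\alpha+\tilde K+h/5)+\tilde K/4$, which implies the claim.
\end{proof}

By \eqref{eq:frame} and \eqref{eq:rho},
\[
\mathsf Y=\Ric[w]+2h-\frac{s^2}m\tau+mT[f]+T_{55}.
\]
Also $\Ric[w]=\ell T[w]-km$, $T[f]=T[w]+T_{44}-T_{33}$ and $\ell h=\rho+k$. Therefore
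\[
\frac{mh-T[w]}\theta+\mathsf Y=m(\rho-\tau)+\frac\tau m+(m^2+2)h+\tfrac54\bigl(mh-T[w]\bigr)+m(T_{44}-T_{33})+T_{55}.
\]
Set $a=\eps\rho$, so that $h=a+\kappa$. Define $b_1,b_2,b_3$, $\Gamma$ and $\Sigma$ by
\begin{gather*}
\Ric_{33}=\tfrac12\rho+b_1-b_3,\qquad\Ric_{44}=\tfrac12\rho+b_1+b_3,\qquad\Ric_{55}=\tfrac12\rho+b_2,\\
\Gamma=\tfrac34\rho^2-b_1^2-\tfrac12b_2^2,\qquad\Sigma=\tfrac34(\rho+E-\tau)+\frac\tau m.
\end{gather*}
Note that $\sigma=\frac72\rho+2b_1+b_2$ and $mh-T[w]=\frac12ma-\eps(mb_1-b_3)$. Lemmas \ref{lem:main} and \ref{lem:P} now give
\begin{equation}\label{eq:reduced}
\begin{aligned}
Z(Q(R))&\geq\theta h\Bigl[\Sigma-\frac{\delta\Gamma}{\theta h}-mE+\bigl(m^2-\tfrac15m+\tfrac{11}5\bigr)h+\bigl(\tfrac58m+\tfrac12\bigr)a+\kappa\Bigr]\\
&\qquad+\theta h\eps\Bigl[-\tfrac54mb_1+b_2+\bigl(2m+\tfrac54\bigr)b_3\Bigr]+\delta\bigl(b_1^2+\tfrac12b_2^2+2b_3^2\bigr).
\end{aligned}
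\end{equation}

\begin{lem}\label{lem:Gamma}
We have
\[
\Sigma-\frac{\delta\Gamma}{\theta h}\geq\frac3{4m}\bigl(\tfrac54a+E+h\bigr)-\tfrac34h-\bigl(\tfrac49m+2\bigr)a-\bigl(\tfrac5{18}m+\tfrac54\bigr)\kappa.
\]
\end{lem}

\begin{proof}
If $\Gamma\leq0$, this follows from $\Sigma\geq\frac3{4m}(\rho+E)$ and $\rho\geq4a$. So assume $\Gamma>0$.

\emph{Step 1: a lower bound for $\Sigma$.} Let $u=(e_3+ie_4)/\sqrt2$, so that $T[u]=\kappa+\frac12a+\eps b_1$. We claim that $T[u]\leq2H-h$. This is clear if $b_1\leq\rho/2$. Otherwise $\sigma=2\rho+2\Ric[u]+\Ric_{55}\geq3\rho$, because $\Ric[u]+\Ric_{55}\geq0$ by our assumption on null vectors. Then $H\geq\sqrt{3/2}\,a+\kappa$, whereas $\Gamma>0$ gives $T[u]\leq\frac12(1+\sqrt3)a+\kappa$. Since $\frac12(1+\sqrt3)<\sqrt6-1$, the claim follows.

From $w\pm if=e^{\pm\vartheta}(e_3\pm ie_4)$ and \eqref{eq:first} we get $R[z\wedge(e_3\pm ie_4)]=e^{\mp2\vartheta}\tau/m$. Equivalently,
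\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}=2\tau,\qquad R_{1234}=\frac sm\tau.
\]
Apply \eqref{eq:global} to $z_1=z+e^{i\phi}\bar u$ and $z_2=\bar z_1$, and average in $\phi$. The result is
\[
K+R_{3434}-3R_{1234}+\tau\geq-4\bigl(h+T[u]+\tfrac k4\bigr)\geq-4(h+E).
\]
On the other hand, $2b_1-b_2=2(K+R_{3434})+4\tau-\frac52\rho$ by \eqref{eq:rho}. Put $b=|2b_1-b_2|$. Since $s/m\geq1-m^{-2}$, we obtain
\[
\Bigl(1-\frac3{4m^2}\Bigr)\tau\leq\tfrac18b+\tfrac5{16}\rho+E+h.
\]
Now $\Sigma=\frac34(\rho+E)-(\frac34-\frac1m)\tau$, and $\frac34-\frac1m\leq\frac34(1-\frac1m)(1-\frac3{4m^2})$ for $m\geq1$. Hence
\begin{equation}\label{eq:Sigma}
\Sigma\geq\Sigma_0+\frac3{4m}\bigl(\tfrac54a+E+h\bigr)-\tfrac34h,\qquad\text{where }\Sigma_0=\tfrac{33}{64}\rho-\tfrac3{32}b.
\end{equation}

\emph{Step 2: an upper bound for $\Gamma$.} By the Cauchy--Schwarz inequality, $\Gamma\leq\frac34\rho^2-\frac16(2b_1\pm b_2)^2$. The minus sign gives $b\leq3\rho/\sqrt2$, and also the first two inequalities in
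\[
\Sigma_0\geq\tfrac3{10}\rho,\qquad\Gamma\leq2\rho\Sigma_0,\qquad\Gamma\leq\tfrac14\rho\sigma.
\]
The plus sign gives the third. Put $\omega=a\kappa/h$. By \eqref{eq:parameters},
\[
\frac{\delta\Gamma}h=\frac{\frac12\eps^2\Gamma+4\eps\delta\Gamma}h\leq\frac{\frac38a^2+a\kappa}h=\tfrac38a+\tfrac58\omega,
\]
and, since $\delta\ell=\frac12\eps+4\delta$,
\[
\frac{\delta\Gamma}{\theta h}=\frac{\eps\Gamma}{2h}+\bigl(m+\tfrac{21}4\bigr)\frac{\delta\Gamma}h\leq\frac ah\Sigma_0+\bigl(m+\tfrac{21}4\bigr)\bigl(\tfrac38a+\tfrac58\omega\bigr).
\]
Moreover $k\geq h+3\kappa$, so $\Sigma_0-\frac ah\Sigma_0\geq\frac3{10}\frac{\kappa\rho}h=\frac3{10}\frac{ka}h\geq\frac3{10}(a+3\omega)$. Therefore
\[
\frac{\delta\Gamma}{\theta h}-\Sigma_0\leq\bigl(\tfrac38m+1.67\bigr)a+\bigl(\tfrac58m+2.39\bigr)\omega.
\]
The lemma follows from \eqref{eq:Sigma} and $\omega\leq\frac19a+\frac49\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reaction} for type I]
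Insert Lemma \ref{lem:Gamma} into \eqref{eq:reduced}. The coefficient of $E$ becomes $-m'$, where $m'=m-\frac3{4m}>0$. Since $2H\leq h+h_+$,
\[
E\leq h_++\tfrac k4=\tfrac{35}{16}a+2\kappa+\tfrac58\eps(2b_1+b_2).
\]
After this substitution, the terms free of $b_1,b_2,b_3$ are at least
\[
\theta h\Bigl[\Bigl(m^2-2.21\,m-0.05+\frac{3.32}m\Bigr)a+\Bigl(m^2-2.48\,m+1.2+\frac{2.25}m\Bigr)\kappa\Bigr].
\]
As $\frac1m\geq1-\frac m4$, this is at least $\theta h^2(m^2-3.05\,m+3.25)$. The other terms are
\[
\theta h\eps\Bigl[-\tfrac54(m+m')b_1+\bigl(1-\tfrac58m'\bigr)b_2+\bigl(2m+\tfrac54\bigr)b_3\Bigr]+\delta\bigl(b_1^2+\tfrac12b_2^2+2b_3^2\bigr).
\]
Their minimum over $b_1,b_2,b_3$ equals
\[
-\frac{\theta^2h^2\eps^2}{4\delta}\Bigl[\tfrac{25}{16}(m+m')^2+2\bigl(1-\tfrac58m'\bigr)^2+\tfrac12\bigl(2m+\tfrac54\bigr)^2\Bigr].
\]
From $(m+m')^2\leq4m^2-\frac{39}{16}$ and $m-\frac34\leq m'\leq m$, the bracket is at most $9.04\,m^2+0.85\leq10m^2$. Furthermore
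\[
\frac{\theta\eps^2}{4\delta}\leq\frac12\cdot\frac{\eps(1-4\eps)}{1+\frac94\eps}\leq\frac1{40}.
\]
So the minimum is at least $-\frac14\theta h^2m^2$, and
\[
Z(Q(R))\geq\theta h^2\bigl(\tfrac34m^2-3.05\,m+3.25\bigr)\geq\tfrac1{20}\theta mh^2.
\]
The last step holds because $3.1^2<3\cdot3.25$. Finally $\theta m\geq\eps/2$ and $h\geq\kappa\geq\eps^2\sigma/2$.
\end{proof}

\section{Proof of the pinching estimate}\label{sec:HI}

Let $(M^5,g(t))$ be as in Theorem \ref{thm:HI}. For $\eps\in(0,\eps_0]$ define
\[
\nu_\eps=\min\{\nu\in\mathbb R:R+\nu I\in\mathcal C_\eps\}.
\]
This is a finite convex function of $R$, hence a continuous function on $M\times(0,t_*)$.

\begin{lem}\label{lem:step}
There is an absolute $c_1>0$ with the following property. Let $0<\eps<\eps'\leq\eps_0$ with $\eps'-\eps\leq c_1\eps^5$, and let $\Lambda\geq1$. If $\nu_{\eps'}\leq\Lambda/t$ everywhere, then $\nu_\eps\leq2\Lambda/t$ everywhere.
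\end{lem}

\begin{proof}
Consider a point where $\nu=\nu_\eps>2\Lambda/t$, and put $S=R+\nu I\in\partial\mathcal C_\eps$. Its scalar curvature satisfies $\sigma_S\geq20\nu$. Its isotropic curvature is positive, and its Ricci tensor is nonnegative on null vectors by Lemma \ref{lem:ric}. By Lemma \ref{lem:cones}(iii), $Z(S)=0$ for some $Z$ of type I or II.

By \eqref{eq:PIC}, $|Q(S)-Q(R)|\leq C\nu\sigma_S$. Comparing term by term, $|Z(G)|\leq C|G|\,Z(I)$ for every algebraic curvature tensor $G$. So Proposition \ref{prop:reaction} gives
\begin{equation}\label{eq:ZQR}
Z(Q(R))\geq c\,\eps^5\mathsf n\,\sigma_S^2-C\nu\sigma_SZ(I).
\end{equation}
Let $Z'$ be the functional defined by the same vectors as $Z$, with $\eps'$ in place of $\eps$. Then $Z(I)\leq Z'(I)$. Since $\nu/2\geq\nu_{\eps'}$, we have $S-\frac\nu2I\in\mathcal C_{\eps'}$. The functions $\delta$ and $\delta/\eps$ are Lipschitz on $(0,\eps_0]$, so
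\[
\tfrac\nu2Z(I)\leq\tfrac\nu2Z'(I)\leq Z'(S)=Z'(S)-Z(S)\leq C(\eps'-\eps)\,\mathsf n\,\sigma_S\leq Cc_1\eps^5\mathsf n\,\sigma_S.
\]
If $c_1$ is small enough, \eqref{eq:ZQR} thus implies $Z(Q(R))\geq\nu\sigma_SZ(I)\geq\nu^2Z(I)$.

Extend the frame at the given point by radial parallel transport in space, and as an evolving orthonormal frame in time. Keep the components of the vectors defining $Z$ constant. Since $Z\geq0$ on $\mathcal C_\eps$, the smooth function $-Z(R)/Z(I)$ touches $\nu_\eps$ from below. At the point, its heat operator equals $-2Z(Q(R))/Z(I)\leq-\nu^2$. The conclusion follows from Lemma \ref{lem:loc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HI}]
Let $\eps_j=\eps_0(1+c_2j)^{-1/4}$ for integers $j\geq0$. If the absolute constant $c_2>0$ is small, then $\eps_j-\eps_{j+1}\leq c_1\eps_{j+1}^5$ for all $j$. Lemma \ref{lem:cones}(i) gives $\nu_{\eps_0}\leq0$, so $\nu_{\eps_j}\leq2^j/t$ by Lemma \ref{lem:step} and induction. Applying Lemma \ref{lem:cones}(ii) to $R+2^jt^{-1}I$, we find
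\[
\sec^{\mathbb C}\geq-C(1+j)^{-1/4}\sigma-C\,\frac{2^j}t\qquad\text{for all }j\geq0.
\]
At a given point choose $j$ with $2^j\leq\sqrt{1+t\sigma}<2^{j+1}$. Then $1+j\geq c\log(2+t\sigma)$ and $2^j\leq C(1+t\sigma)\bigl(\log(2+t\sigma)\bigr)^{-1/4}$, which proves the estimate.
\end{proof}

\section{Ancient solutions}\label{sec:ancient}

\begin{proof}[Proof of Theorem \ref{thm:ancient}]
Fix a point $(x,t)$, and apply Theorem \ref{thm:HI} to the flow started at time $t-r$, with $r>0$. At $(x,t)$ this gives
\[
\sec^{\mathbb C}\geq-C_0\bigl(\sigma+r^{-1}\bigr)\bigl(\log(2+r\sigma)\bigr)^{-1/4}.
\]
Whether or not $\sigma(x,t)=0$, the right-hand side tends to zero as $r\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ancient}]
By \cite{CW}, a complete, noncompact, simply connected manifold with $\sec^{\mathbb C}\geq0$ is the Riemannian product of its soul and a manifold diffeomorphic to a Euclidean space. This gives (a). By \cite{Bre09}, a complete, weakly PIC2 Ricci flow with bounded curvature on $[t_0,t_1]$ satisfies
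\[
\partial_t\sigma+\frac{\sigma}{t-t_0}+2\langle\nabla\sigma,X\rangle+2\Ric(X,X)\geq0.
\]
Letting $t_0\to-\infty$ gives (b). Finally, the potential of a complete gradient Ricci soliton has a complete gradient field \cite{Zha}. A steady one therefore generates a complete ancient solution, to which Theorem \ref{thm:ancient} applies.
\end{proof}

\begin{thebibliography}{BCW19}

\bibitem[BCW19]{BCW} R. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. \textbf{217} (2019).

\bibitem[Bre09]{Bre09} S. Brendle, \emph{A generalization of Hamilton's differential Harnack inequality for the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem[Bre19]{Bre19} S. Brendle, \emph{Ricci flow with surgery on manifolds with positive isotropic curvature}, Ann. of Math. (2) \textbf{190} (2019).

\bibitem[BN23]{BN} S. Brendle and K. Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. \textbf{27} (2023).

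\bibitem[BS09]{BS} S. Brendle and R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem[BT26]{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions}, arXiv:2610.02325.

\bibitem[CW15]{CW} E. Cabezas-Rivas and B. Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem[CX25]{CX25} H.-D. Cao and J. Xie, \emph{Four-dimensional gradient Ricci solitons with (half) nonnegative isotropic curvature}, J. Math. Pures Appl. \textbf{197} (2025).

\bibitem[CX26]{CX26} H.-D. Cao and J. Xie, \emph{Four-dimensional ancient solutions to the Ricci flow with nonnegative isotropic curvature}, arXiv:2612.39757.

\bibitem[Che09]{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

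\bibitem[Che24]{ZChen} Z. Chen, \emph{Manifolds with positive isotropic curvature of dimension at least nine}, preprint (2024).

\bibitem[Cho26]{Cho} J. H. Cho, \emph{Pinching cones for positive isotropic curvature in dimensions seven and eight}, arXiv:2608.26598.

\bibitem[CL23]{CL} J. H. Cho and Y. Li, \emph{Ancient solutions to the Ricci flow with isotropic curvature conditions}, Math. Ann. \textbf{387} (2023).

\bibitem[Ham86]{Ham86} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986).

\bibitem[Ham95]{Ham95} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem[Ham97]{Ham97} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. \textbf{5} (1997).

\bibitem[Ive93]{Ivey} T. Ivey, \emph{Ricci solitons on compact three-manifolds}, Differential Geom. Appl. \textbf{3} (1993).

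\bibitem[LN20]{LN} X. Li and L. Ni, \emph{K\"ahler--Ricci shrinkers and ancient solutions with nonnegative orthogonal bisectional curvature}, J. Math. Pures Appl. \textbf{138} (2020).

\bibitem[MM88]{MM} M. Micallef and J. D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. (2) \textbf{127} (1988).

\bibitem[Mok88]{Mok} N. Mok, \emph{The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature}, J. Differential Geom. \textbf{27} (1988).

\bibitem[Ngu10]{Ngu} H. Nguyen, \emph{Isotropic curvature and the Ricci flow}, Int. Math. Res. Not. (2010).

\bibitem[Per02]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Wil13]{Wil} B. Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. \textbf{679} (2013).

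\bibitem[Xu26]{Xu} Y. Xu, \emph{Classification of gradient shrinking Ricci solitons with positive isotropic curvature}, arXiv:2612.21039.

\bibitem[Zha09]{Zha} Z.-H. Zhang, \emph{On the completeness of gradient Ricci solitons}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\end{thebibliography}

\end{document}
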